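\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\from}{\colon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Ergodic maps and the cohomology of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the quasi-isometry invariance of cohomology from nilpotent groups to solvable groups of exponential growth. We prove that quasi-isometric polycyclic groups have the same Betti numbers in every degree, once these are summed over finite-dimensional unitary coefficients. For lattices in real-triangulable Lie groups, the sums are the ordinary Betti numbers.

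We also prove that the real cohomology algebra is a quasi-isometry invariant among split solvable groups of finite rank, which need not be polycyclic or finitely presented. Both proofs average pullbacks against an ergodic measure, as Antonelli and Young do for nilpotent groups. In the solvable case the average need not preserve cup products, and the main point is to control this failure.
\end{abstract}

\maketitle

\section{Introduction}

How much of the cohomology of a solvable group can be read from its large-scale geometry? For nilpotent groups the answer is known. Shalom \cite{Sh} proved that their Betti numbers are quasi-isometry invariants, Sauer \cite{Sa} proved the same for their real cohomology algebras, and Gotfredsen and Kyed \cite{GK} treated nilpotent Lie groups. Antonelli and Young \cite{AY} then constructed the isomorphism geometrically: they pass to an ergodic limit of translates of a quasi-isometry and average the pullbacks of invariant forms.

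The next case is that of polycyclic groups. Call a Lie group \emph{triangulable} if it is connected, simply connected and solvable, and its adjoint representation is triangular over $\R$. Every polycyclic group is quasi-isometric to a unimodular triangulable group, and Cornulier \cite{C18} conjectured that quasi-isometric triangulable groups are isomorphic. This predicts that Shalom's theorem extends to polycyclic groups. Shalom's methods handle degree one, and for several families there are rigidity theorems due to Farb--Mosher \cite{FM}, Eskin--Fisher--Whyte \cite{EFW}, Dymarz \cite{Dy} and Peng \cite{Pe}. Recently OpenAI \cite{OAI} proved that a group quasi-isometric to a polycyclic group is virtually polycyclic, but that theorem does not compare the ambient Lie groups. The nilpotent proofs do not apply either. They use the vanishing of reduced cohomology in all degrees for unitary representations without invariant vectors, and this fails for groups of exponential growth.

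In this paper we prove the predicted invariance of Betti numbers for all polycyclic groups. We begin with some notation. Let $G$ be triangulable, with nilradical $K_G$. The \emph{height map} is the projection $\pi_G\from G\to W_G:=G/K_G$ onto a vector group. Given a linear identification $W_G=W_H=W$, a map $f\from G\to H$ is \emph{height-respecting} if $\pi_H\circ f=\pi_G$. If $f$ has bounded derivatives, its \emph{hull} $X$ is the closure of the set of translates
\[
(f\cdot g)(x):=f(g)^{-1}f(gx),\qquad g\in G.
\]
For a $G$--invariant probability measure $\mu$ on $X$, we define the \emph{amenable average} $P\from C^*(\fh)\to C^*(\fg)$ by
\begin{equation}\label{eq:P}
P\omega:=\int_X(\phi^*\omega)_1\ud\mu(\phi).
\end{equation}
We filter these complexes by the powers of the ideal generated by $W^*$, and write $\gr H^*$ for the associated graded algebra of the cohomology.

\begin{thm}\label{thm:average}
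Let $f\from G\to H$ be a height-respecting quasi-isometry with bounded derivatives between triangulable groups, and let $\mu$ be an ergodic invariant probability measure on its hull. Then $P$ induces
\begin{enumerate}
\item a $W$--equivariant isomorphism of algebras $H^*(\fk_H)\to H^*(\fk_G)$;
\item an isomorphism of graded vector spaces $H^*(\fh;U)\to H^*(\fg;U)$ for every finite-dimensional $W$--module $U$;
\item an isomorphism of algebras $\gr H^*(\fh)\to\gr H^*(\fg)$.
\end{enumerate}
\end{thm}

The isomorphism $H^*(\fh)\to H^*(\fg)$ need not be multiplicative, even when $G=H$; see Remark~\ref{rem:example}. Height-respecting maps are supplied by the bounded height theorem of \cite{OAI}.

\begin{prop}\label{prop:existence}
If $G$ and $H$ are quasi-isometric unimodular triangulable groups, then for some identification $W_G=W_H$ there are $f$ and $\mu$ as in Theorem~\ref{thm:average}.
\end{prop}

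Ordinary Betti numbers of polycyclic groups are not invariant, even after passing to finite index (compare \cite{Sh}). For instance, let $B\in SL_4(\Z)$ have characteristic polynomial $x^4-x^3-x^2-x+1$. Every finite-index subgroup of $\Z^4\rtimes_B\Z$ has $b_1=1$, but this group is quasi-isometric to $\mathrm{Sol}\times\R^2$, which has a lattice with $b_1=3$. The missing classes have coefficients in unitary characters, so we set
\[
\beta_j(\Gamma):=\sum_V\dim V\cdot\dim H^j(\Gamma;V),
\]
where $V$ ranges over the finite-dimensional irreducible unitary representations of $\Gamma$.

\begin{thm}\label{thm:polycyclic}
Let $\Gamma$ and $\Lambda$ be quasi-isometric virtually polycyclic groups. Then $\beta_j(\Gamma)=\beta_j(\Lambda)<\infty$ for all $j$. If both are lattices in triangulable groups, then $b_j(\Gamma)=b_j(\Lambda)$ for all $j$.
\end{thm}

Our last result recovers the cup product, and it does not rely on \cite{OAI}. Call a finitely generated group \emph{split} if it has the form $K\rtimes A$, where $K$ is torsion-free nilpotent of finite rank and $A\cong\Z^k$ acts on the real Malcev Lie algebra of $K$ by diagonalizable maps with positive eigenvalues. We do not assume that $K$ is finitely generated. Examples include torsion-free finitely generated nilpotent groups, the solvable Baumslag--Solitar groups $BS(1,N)$ with $N\ge1$, and the groups of invertible upper triangular matrices over $\Z[1/N]$ with positive diagonal.

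\begin{thm}\label{thm:split}
Quasi-isometric split groups have isomorphic real cohomology algebras.
\end{thm}

The case $k=0$ is Sauer's theorem. For polycyclic groups that are not split, we obtain the cup product only up to the filtration in Theorem~\ref{thm:average}(3), and we do not prove the invariance of the full algebra.

\subsection*{Outline of paper}
Section~\ref{sec:prelim} states the results that we quote, and Section~\ref{sec:height} proves Proposition~\ref{prop:existence}. In Section~\ref{sec:average} we apply the theorem of Antonelli and Young to each $K_G$--ergodic component of $\mu$. The resulting isomorphisms turn out to be independent of the component, and a spectral sequence argument gives Theorem~\ref{thm:average}. Section~\ref{sec:polycyclic} deduces Theorem~\ref{thm:polycyclic}.

Section~\ref{sec:vanishing} proves a substitute for the missing vanishing theorem: for a split group, the unwanted reduced cohomology is annihilated by the top class of $A$. In Section~\ref{sec:cup} we show that quasi-isometries preserve this class, and we prove Theorem~\ref{thm:split}.

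\section{Preliminaries}\label{sec:prelim}

Lie groups carry left-invariant Riemannian metrics, and $C^*(\fg)$ is the algebra of real left-invariant forms. A smooth map has \emph{bounded derivatives} if the coefficients of its differential in left-invariant frames are bounded, together with all their left-invariant derivatives. The hull of such a map is compact for $C^\infty$ convergence on compact sets, and $\phi\mapsto\phi\cdot g$ is a continuous right action on it. The exponential map of a triangulable group is a diffeomorphism.

\begin{thm}[{\cite[Theorem 1.1]{AY}}]\label{thm:AY}
Let $\psi\from K\to K'$ be a quasi-isometry with bounded derivatives between simply connected nilpotent Lie groups, with $\psi(1)=1$. Suppose that $\psi$ is \emph{ergodic}, i.e., the law of $\psi\cdot k$, for $k$ uniform in the ball $B_n\subset K$, converges to an ergodic measure. Then
\[
\overline{\psi^*}\omega:=\lim_{n\to\infty}\frac1{|B_n|}\int_{B_n}(\psi^*\omega)_k\ud k
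\]
induces an isomorphism of algebras $H^*(\fk')\to H^*(\fk)$.
\end{thm}

\begin{thm}[Uniform bounded height {\cite[\S1.2]{OAI}}]\label{thm:OAI}
Let $G$ be unimodular and triangulable. There is a finite subgroup $\mathcal B\subset GL(W_G)$ such that for every quasi-isometry $\Phi\from G\to G$ there is a $B\in\mathcal B$ for which
\[
\|\pi_G\Phi(g)-\pi_G\Phi(1)-B\pi_G(g)\|
\]
is bounded in terms of $G$ and the quasi-isometry constants of $\Phi$.
\end{thm}

For a countable group, we give cochains the topology of pointwise convergence. Reduced cohomology $\Hb^*$ is the space of cocycles modulo the closure of the coboundaries. It agrees with $H^*$ for finite-dimensional coefficients. The following results also apply to real Hilbert spaces, by complexification.

\begin{thm}[{\cite[Theorem 4.1.3]{Sh}, after \cite{Bl}}]\label{thm:Shalom}
If $K$ is finitely generated and nilpotent and $V$ is a unitary representation with $V^K=0$, then $\Hb^*(K;V)=0$.
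\end{thm}

\begin{thm}[\cite{CT}]\label{thm:CT}
If $\Gamma$ is a finitely generated solvable group of finite Pr\"ufer rank and $V$ is a unitary representation with no nonzero finite-dimensional subrepresentation, then $\Hb^1(\Gamma;V)=0$.
\end{thm}

\section{Height-respecting maps}\label{sec:height}

\subsection{Comparing heights}
Theorem~\ref{thm:OAI} concerns self-maps. We transfer it to maps between different groups with the quasi-action argument used in \cite{EFW,OAI}.

\begin{lemma}\label{lem:height}
Let $F\from G\to H$ be a quasi-isometry between unimodular triangulable groups. There is a linear identification $W_G=W_H$ for which $\pi_HF-\pi_G$ is bounded.
\end{lemma}

\begin{proof}
We may assume $F(1)=1$. Let $\bar F$ be a quasi-inverse and let $t:=\pi_G\bar F$. The maps $\Phi_h(g):=\bar F(hF(g))$, $h\in H$, are quasi-isometries of $G$ with uniform constants, so
\[
\pi_G\Phi_h(g)=t(h)+B_h\pi_G(g)+O(1)
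\]
for a unique $B_h\in\mathcal B$. Since $\Phi_{hh'}$ is at bounded distance from $\Phi_h\Phi_{h'}$, the map $h\mapsto B_h$ is a homomorphism. It is trivial because $H$ is divisible and $\mathcal B$ is finite. Taking $g=\bar F(h')$ gives $t(hh')=t(h)+t(h')+O(1)$. As $H$ is solvable, $t$ is at bounded distance from a homomorphism $\tau\from H\to W_G$, which is locally bounded and hence continuous.

We have $\tau F=\pi_G+O(1)$. Thus $\tau$ is onto, its kernel $L$ is connected, and $F$ induces a coarse equivalence from $K_G$ to $L$. A coarse equivalence between connected Lie groups is a quasi-isometry for their intrinsic metrics, so $L$ has polynomial growth. By \cite{Gu}, its adjoint operators have purely imaginary eigenvalues. These eigenvalues are also real, so $L$ is nilpotent and $L\subset K_H$. Hence $\dim W_H\le\dim W_G$. By symmetry equality holds, so $L=K_H$ and $\tau$ gives the identification.
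\end{proof}

\subsection{Constructing height-respecting maps}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
Let $F$ be as in Lemma~\ref{lem:height}. We smooth it using the left-equivariant interpolation $[h,h']_s:=h\exp(s\log(h^{-1}h'))$. Choose a maximal $1$--separated set $\{g_i\}\subset G$, and color it with colors $1,\dots,m$ so that points at distance at most $6$ have different colors. Let $\rho\from G\to[0,1]$ be smooth, equal to $1$ on $B_2$, and supported in $B_3$. Put $f_0:=F$. For $1\le c\le m$, put
\[
f_c(g):=[f_{c-1}(g),F(g_i)]_{\rho(g_i^{-1}g)}
\]
if $g\in g_iB_3$ for some $g_i$ of color $c$, and $f_c(g):=f_{c-1}(g)$ otherwise.

Each $f_c$ is at bounded distance from $F$. On any unit ball, one of the bump functions is identically $1$, so there $f_m$ is obtained from a constant map by at most $m$ smooth interpolations. After translating the source and the target, the parameters of these interpolations lie in a fixed compact set. Thus $f_m$ has bounded derivatives.

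Let $\sigma\from W\to H$ be a smooth section of $\pi_H$. The function $\pi_G-\pi_Hf_m$ is bounded and has bounded derivatives, so
\[
f(g):=f_m(g)\,\sigma\big(\pi_G(g)-\pi_Hf_m(g)\big)
\]
is a height-respecting quasi-isometry with bounded derivatives. Since $G$ is amenable, the hull of $f$ carries an invariant probability measure, and any extreme such measure is ergodic.
\end{proof}

\section{Amenable averages and the nilradical}\label{sec:average}

Fix $f$, $X$ and $\mu$ as in Theorem~\ref{thm:average}, and write $K=K_G$ and $K'=K_H$. Every $\phi\in X$ is a height-respecting quasi-isometry, so it restricts to a map $K\to K'$ with bounded derivatives. The restriction is coarsely onto, because a point whose image is near $K'$ has bounded height. It is therefore a coarse equivalence, and hence a quasi-isometry for the intrinsic metrics. Averaging these restrictions as in \eqref{eq:P} gives a chain map $P_K\from C^*(\fk')\to C^*(\fk)$.

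Since $\mu$ need not be ergodic for $K$, the map $P_K$ is a priori only an average of isomorphisms. The main step is the following lemma.

\begin{lemma}\label{lem:fiber}
The map $P_K$ induces a $W$--equivariant isomorphism of algebras $H^*(\fk')\to H^*(\fk)$.
\end{lemma}

We use the universal pullback of \cite{AY}. Let $\mathcal A$ be the algebra of continuous functions on $X$ whose derivatives of all orders along the $G$--action exist and are continuous. Define
\[
T^\sharp\from C^*(\fh)\to C^*(\fg;\mathcal A),\qquad (T^\sharp\omega)(\phi):=(\phi^*\omega)_1.
\]
Since $(T^\sharp\omega)(\phi\cdot g)=(\phi^*\omega)_g$, this is a map of differential graded algebras. It is the identity on $\wedge^*W^*$, because each $\phi$ respects heights. Integration against $\mu$ is a map of $\fg$--modules $\mathcal A\to\R$, so $P$ is a $\wedge^*W^*$--linear chain map.

For a $\fg$--module $V$ on which $\fk$ acts trivially, our filtration of $C^*(\fg;V)$ gives the Hochschild--Serre spectral sequence. It has
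\begin{equation}\label{eq:E1}
E_1^{p,q}=\wedge^pW^*\otimes H^q(\fk)\otimes V,
\end{equation}
and $d_1$ is the Chevalley--Eilenberg differential of the $W$--module $H^q(\fk)\otimes V$.

\begin{proof}[Proof of Lemma~\ref{lem:fiber}]
Let $\mathbb E$ be the orthogonal projection of $L^2(\mu)$ onto the $K$--invariant functions. It commutes with $G$, because $K$ is normal, so it maps $\mathcal A$ to the space $V$ of smooth vectors in $L^2(\mu)^K$. The chain map $\mathbb E\circ T^\sharp\from C^*(\fh)\to C^*(\fg;V)$ is $\wedge^*W^*$--linear. On the pages \eqref{eq:E1} it therefore has the form $1\otimes Q$, where
\[
Q\in E\otimes V,\qquad E:=\Hom(H^*(\fk'),H^*(\fk)).
\]
We view $Q$ as a function $X\to E$. Its integral is the map induced by $P_K$.

By the pointwise ergodic theorem \cite{Li} and the ergodic decomposition for $K$, almost every $\phi$ equidistributes along the balls of $K$ with respect to its ergodic component. Restriction to $K$ is continuous and $K$--equivariant, so $\phi|_K$ is an ergodic map and $Q(\phi)=\overline{(\phi|_K)^*}$. By Theorem~\ref{thm:AY}, $Q(\phi)$ is almost surely an isomorphism of algebras.

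Because $1\otimes Q$ commutes with $d_1$, the tensor $Q$ is $W$--invariant. Thus it defines a $W$--equivariant map $E^*\to V$, whose image $V_0$ is spanned by the matrix entries of $Q$. Each $w\in W$ has real eigenvalues on $E^*$, since $G$ and $H$ are triangulable, and so it has real eigenvalues on $V_0$. But $w$ is skew-symmetric on $V_0\subset L^2(\mu)$, so it acts by zero. The entries of $Q$ are therefore $G$--invariant, and by ergodicity they are constant. Hence $Q$ is almost everywhere equal to its integral, which is a $W$--equivariant isomorphism of algebras.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Part (1) is Lemma~\ref{lem:fiber}. Let $w_i$ be a basis of $W$, with dual basis $w^i$. The differential of $C^*(\fg;U)=C^*(\fg)\otimes U$ is $\mathrm d\otimes1+\sum_i(w^i\wedge\cdot)\otimes w_i$, and the same formula holds for $\fh$. Since $P$ is $\wedge^*W^*$--linear, $P\otimes1$ is a filtered chain map. On the pages \eqref{eq:E1} it is $1\otimes P_K\otimes1$, which is an isomorphism. The filtrations are finite, so this proves (2). When $U=\R$, the map on $E_1$ is multiplicative. So are the maps it induces on all later pages, and this proves (3).
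\end{proof}

\begin{remark}\label{rem:example}
The map $P$ need not preserve cup products. We use a H\"older shear of the kind appearing in \cite{Dy}, chosen to have divergent L\'evy area. Let $G=\R^6\rtimes\R$ have weights $(\lambda_1,\dots,\lambda_6)=(2,1,1,-1,-1,-2)$, with invariant forms $\mathrm dt$ and $\theta_i=e^{-\lambda_it}\mathrm dx_i$. Let $\rho$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\varphi_j=e^{-2j}x_1$ and
\[
z(x_1,t):=\sum_{j\in\Z}e^j\big(\rho(t-j)e^{i\varphi_j}-1\big).
\]
Let $f\from G\to G$ add $z$ to $x_2+ix_3$ and fix the other coordinates. Then $e^{-t}\mathrm dz=a\theta_1+b\,\mathrm dt$, where
\[
a=i\sum_je^{t-j}\rho(t-j)e^{i\varphi_j},\qquad b=\sum_je^{j-t}\rho'(t-j)e^{i\varphi_j}.
\]
Thus $f$ is bilipschitz and has bounded derivatives. The frequencies $e^{-2j}$ are rationally independent, so taking the phases independent and uniform, and $t$ uniform modulo $1$, defines an ergodic measure on the hull. The means of $a$ and $b$ vanish, while the mean of $\operatorname{Im}(\bar ba)$ is $\int\rho\rho'=-\frac12$. For the closed forms $\alpha=\theta_2\theta_4$ and $\alpha'=\theta_3\theta_5$, we get $P\alpha=\alpha$ and $P\alpha'=\alpha'$, but
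\[
P(\alpha\alpha')=\alpha\alpha'+\tfrac12\,\mathrm dt\,\theta_1\theta_4\theta_5.
\]
The last term has weight zero and is not exact.
\end{remark}

\section{Quasi-isometries and Betti numbers}\label{sec:polycyclic}

To pass from Lie groups to polycyclic groups, we identify $\beta_j$ with a Betti number of a Lie algebra. The computation is a variant of those of Hattori \cite{Ha} and Kasuya \cite{Ka}.

\begin{lemma}\label{lem:model}
Every virtually polycyclic group $\Gamma$ is quasi-isometric to a unimodular triangulable group $G$ with $\beta_j(\Gamma)=\dim H^j(\fg)$ for all $j$. If $\Gamma$ is a lattice in a triangulable group, then $\beta_j(\Gamma)=b_j(\Gamma)$.
\end{lemma}

\begin{proof}
By Shapiro's lemma and Frobenius reciprocity, $\beta_j$ does not change when we pass to a finite-index subgroup. So we may assume that $\Gamma$ is a lattice in a simply connected solvable Lie group $S$ \cite[Theorem 4.28]{Ra}. Let $N$ be the nilradical of $S$. By Mostow's theorem \cite[Chapter III]{Ra}, $\Gamma_N:=\Gamma\cap N$ is a lattice in $N$, and $\Delta:=\Gamma/\Gamma_N$ is a lattice in the vector group $Z:=S/N$.

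We recall the triangulable shadow of $S$ (see \cite{C08}). The elliptic part of the adjoint action, taken with respect to a Cartan subalgebra, gives a compact torus $\Theta\subset\operatorname{Aut}(S)$ acting trivially on $Z$ and a homomorphism $\kappa\from Z\to\Theta$. The set $G:=\{s\,\kappa(s)^{-1}:s\in S\}$ is a closed normal triangulable subgroup of $S\rtimes\Theta=G\rtimes\Theta$, and $G/N=Z$. It is unimodular because $G\rtimes\Theta$ contains a lattice. An element $\gamma\in\Gamma$ acts on $G$ by the automorphism $\kappa(\gamma)$ followed by a left translation. This action is free, proper, cocompact, and isometric for a $\Theta$--invariant metric, so $\Gamma$ is quasi-isometric to $G$.

Let $V$ be a finite-dimensional irreducible unitary representation of $\Gamma$. If it is nontrivial on $\Gamma_N$, then $V^{\Gamma_N}=0$. Theorem~\ref{thm:Shalom} gives $H^*(\Gamma_N;V)=0$, so $H^*(\Gamma;V)=0$. Thus only unitary characters $\chi$ of $\Delta$ contribute to $\beta_j$.

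Decompose $C^*(\fg;\C)=\bigoplus_\chi C_\chi$, where $C_\chi$ consists of the forms with $\gamma^*\omega=\chi(\gamma)\omega$. Then $C_\chi$ is a subcomplex of the forms on $\Gamma\backslash G$ with values in the flat bundle of $\chi$. We claim that it computes $H^*(\Gamma;\chi)$. Compare the Hochschild--Serre spectral sequence of $\fn\subset\fg$ with the Leray spectral sequence of $\Gamma\backslash G\to Z/\Delta$. By Nomizu's theorem \cite{No}, the map on $E_2$ pages is
\[
H^p\big(Z;H^q(\fn;\C)_\chi\big)\to\bigoplus_{\chi'}H^p\big(\Delta;H^q(\fn;\C)_{\chi'}\otimes\chi\big).
\]
On the summand indexed by $\chi'$, the monodromy is the unitary character $\chi/\chi'$ times the action of $Z$, which has positive eigenvalues. If $\chi'\ne\chi$, no composition factor is trivial, and the summand vanishes. If $\chi'=\chi$, filter by $Z$--submodules with one-dimensional quotients. On each quotient $Z$ acts by a positive character. Both sides are $\wedge^pZ^*\otimes\C$ if this character is trivial, and both are zero otherwise. The claim follows.

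Summing over $\chi$ gives $\beta_j(\Gamma)=\dim H^j(\fg)$. If $S$ is triangulable, then $\Theta$ is trivial and only $\chi=1$ contributes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polycyclic}]
The groups $G$ and $H$ given by Lemma~\ref{lem:model} for $\Gamma$ and $\Lambda$ are quasi-isometric. Apply Proposition~\ref{prop:existence} and Theorem~\ref{thm:average}(2) with $U=\R$.
\end{proof}

\section{Split groups and the vanishing lemma}\label{sec:vanishing}

Let $\Gamma=K\rtimes A$ be split. The kernel of the action of $A$ is a direct factor of $A$, because the eigenvalues are positive. We absorb it into $K$ and assume from now on that $A\cong\Z^k$ acts faithfully. Let $\pi\from\Gamma\to W:=A\otimes\R$ be the projection, and let $\nu\in H^k(\Gamma;\R)$ be the pullback of a generator of $H^k(A;\R)=\wedge^kW^*$. The goal of this section is the following lemma.

\begin{lemma}\label{lem:vanishing}
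If $V$ is a unitary representation of $\Gamma$ with $V^\Gamma=0$, then $\nu\smile\Hb^*(\Gamma;V)=0$ and $\Hb^1(\Gamma;V)=0$.
\end{lemma}

We first compute the cohomology of $K$ and $\Gamma$. Let $\fk$ be the Lie algebra of the real Malcev completion $K_\R$.

\begin{lemma}\label{lem:compute}
For every unitary representation $V$ of $K$, there is a natural isomorphism $\Hb^*(K;V)=H^*(\fk)\otimes V^K$. Moreover, as graded algebras,
\[
H^*(\Gamma;\R)\cong\wedge^*W^*\otimes R_\Gamma,\qquad R_\Gamma:=H^*(\fk)^A.
\]
\end{lemma}

\begin{proof}
Write $K$ as an increasing union of lattices $K_j\subset K_\R$. Nomizu's theorem gives compatible isomorphisms $H^*(K_j;\R)=H^*(\fk)$, so $H^*(K;\R)=H^*(\fk)$. It remains to treat the case $V^K=0$. By Theorem~\ref{thm:Shalom}, a cocycle on $K$ has a class
\[
z_j\in\Hb^*(K_j;V)=H^*(\fk)\otimes V^{K_j}.
\]
Restriction from $K_{j+1}$ to $K_j$ is induced by the inclusion $V^{K_{j+1}}\subset V^{K_j}$. So the $z_j$ are all equal, and they lie in $H^*(\fk)\otimes V^K=0$. The cocycle is thus a limit of coboundaries on each $K_j$, and hence on $K$.

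Since $A$ acts diagonalizably, the spectral sequence of $K\to\Gamma\to A$ has $E_2=\wedge^*W^*\otimes R_\Gamma$. The group $\Gamma$ acts affinely on the contractible manifold $K_\R$ and fixes the forms in $C^*(\fk)^A$. This gives an algebra homomorphism $R_\Gamma\to H^*(\Gamma;\R)$ whose composition with restriction to $K$ is the inclusion. Hence the spectral sequence degenerates, and multiplication $\wedge^*W^*\otimes R_\Gamma\to H^*(\Gamma;\R)$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vanishing}]
Diagonalize the action of $A$ on $H^*(\fk)$. The components of an $A$--invariant element of $H^*(\fk)\otimes V^K$ are then eigenvectors of $A$ with positive eigenvalues. By unitarity they are invariant, so
\begin{equation}\label{eq:noinv}
\Hb^*(K;V)^A=0.
\end{equation}

Compute the cohomology of $\Gamma$ on the bundle $BK\times_A\R^k\to\R^k/A$. Its cells are products of a cube in the base with a simplex of the bar construction $BK$. Chain homotopy equivalences between free resolutions are given by finite sums, so this model also computes reduced cohomology.

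For a cochain $z$ on $K$, let $j(z)$ be the cochain that equals $z$ over the top cell of the base and vanishes elsewhere. The map $j$ is continuous and commutes with the differential up to sign. Since $\nu$ is supported on the top cell, the class of $\nu\smile\omega$ is a multiple of the class of $j(\omega|_K)$ for every cocycle $\omega$. The class of $\omega|_K$ is $A$--invariant, so by \eqref{eq:noinv}, $\omega|_K$ is a limit of coboundaries. So is $j(\omega|_K)$, which proves the first assertion.

For the second, write $V$ as a Hilbert sum of finite-dimensional representations and one representation with no nonzero finite-dimensional subrepresentation. A cocycle is the limit of the finite sums of its components, so by Theorem~\ref{thm:CT} we may assume that $V$ is finite-dimensional. Then $A$ acts semisimply on $H^*(K;V)$, and it has no invariants by \eqref{eq:noinv}. The spectral sequence of $K\to\Gamma\to A$ gives $H^*(\Gamma;V)=0$.
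\end{proof}

\section{Quasi-isometries and cup products}\label{sec:cup}

Let $\Gamma=K\rtimes A$ and $\Lambda=K'\rtimes A'$ be quasi-isometric split groups, with $\pi$, $W$, $\nu$ and $\pi'$, $W'$, $\nu'$ as above. For discrete groups, the role of the hull is played by a coupling. By Gromov's criterion \cite[\S2.1]{Sh}, the groups have commuting proper cocompact actions on a locally compact space $\Omega$. These actions are free, because the groups are torsion-free. By amenability, $\Omega/\Lambda$ has an ergodic $\Gamma$--invariant probability measure. We lift it to an ergodic $\Gamma\times\Lambda$--invariant Radon measure on $\Omega$, and set
\[
\mathcal H:=\Hb^*\big(\Gamma\times\Lambda;L^2_{\mathrm{loc}}(\Omega)\big).
\]
The algebras $H^*(\Gamma;\R)$ and $H^*(\Lambda;\R)$ act on $\mathcal H$ by cup product, and the two actions commute in the graded sense. Let $1\in\mathcal H^0$ be the constant function.

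Inflation gives isomorphisms
\begin{equation}\label{eq:induction}
\Hb^*\big(\Gamma;L^2(\Omega/\Lambda)\big)\cong\mathcal H\cong\Hb^*\big(\Lambda;L^2(\Omega/\Gamma)\big),
\end{equation}
which are the induction isomorphisms of \cite{Sh,Sa}. Indeed, a relatively compact fundamental domain identifies $L^2_{\mathrm{loc}}(\Omega)$ with a coinduced module for either group. Hence the augmented rows and columns of the double complex $C^*(\Gamma;C^*(\Lambda;L^2_{\mathrm{loc}}(\Omega)))$ have continuous contractions.

Split each of the two $L^2$ spaces into constants and functions of mean zero. By ergodicity, the functions of mean zero contain no nonzero invariant vectors. So $H^*(\Gamma;\R)$ and $H^*(\Lambda;\R)$ embed in $\mathcal H$ by $\alpha\mapsto\alpha\cdot1$, and Lemma~\ref{lem:vanishing} gives
\begin{equation}\label{eq:nuH}
\nu\,\mathcal H=\nu\,H^*(\Gamma;\R)\cdot1,\qquad\nu'\,\mathcal H=\nu'\,H^*(\Lambda;\R)\cdot1.
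\end{equation}
To compare these subspaces, we need the following lemma.

\begin{lemma}\label{lem:slope}
We have $W^*\cdot1=(W')^*\cdot1$ in $\mathcal H^1$.
\end{lemma}

\begin{proof}
Let $Y$ be a relatively compact Borel fundamental domain for $\Gamma$, with its measure normalized. Let $p\from\Omega\to\Gamma$ be the equivariant map with $p(Y)=1$. By properness, the maps $f_y\from\Lambda\to\Gamma$ given by $f_y(\lambda):=p(\lambda^{-1}y)$, for $y\in Y$, are uniformly Lipschitz and uniformly finite-to-one.

Let $a\in W^*$. The coboundary of the function $a\pi p$ shows that $a\cdot1$ corresponds under \eqref{eq:induction} to the cocycle $\lambda\mapsto a\pi f_\bullet(\lambda)\in L^2(Y)$. Define a homomorphism $s\from\Lambda\to W$ by
\[
s(\lambda):=\int_Y\pi f_y(\lambda)\ud y.
\]
By Lemma~\ref{lem:vanishing}, $\pi f_\bullet-s$ is a limit of coboundaries. Thus $a\cdot1=(a\circ s)\cdot1$, and
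\begin{equation}\label{eq:sublinear}
\|\pi f_\bullet(\lambda)-s(\lambda)\|_{L^2(Y)}=o(|\lambda|).
\end{equation}
View $s$ and $\pi'$ as linear maps on $\Lambda_{\mathrm{ab}}\otimes\R$. It suffices to show that $\ker s\subset\ker\pi'$, since then $(W')^*\cdot1\subset W^*\cdot1$, and the other inclusion follows by symmetry. Suppose that $s(v)=0$ and $\pi'(v)\ne0$. We will count paths in two ways.

We first construct many paths in $\Lambda$. A semisimple automorphism of a nilpotent Lie algebra that is trivial on the abelianization is trivial. So $A'$ acts faithfully on $K'_{\mathrm{ab}}\otimes\mathbb Q$, and we diagonalize this action over a number field $F$. Only finitely many elements of $F$ have height below a given bound. Hence the functions $\log|\xi|$, where $\xi$ ranges over the eigencharacters and $|\cdot|$ over the absolute values of $F$, define a proper map on $A'$. They therefore span $(W')^*$. Choose $\xi$ and $|\cdot|$ so that $\log|\xi|$ is nonzero on $\pi'(v)$.

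Choose $\lambda_0=1,\lambda_1,\ldots\in\Lambda$ with bounded increments $\lambda_{j-1}^{-1}\lambda_j$, so that the image of $\lambda_j$ in $\Lambda_{\mathrm{ab}}\otimes\R$ is $jv+O(1)$. The error can be taken independent of $v$. After replacing $v$ by a suitable multiple, we may thus assume that $|\xi(\lambda_j)|\ge3|\xi(\lambda_{j-1})|$.

There is a nonzero homomorphism $\ell\from K'\to F$ with $\ell(\lambda\kappa\lambda^{-1})=\xi(\lambda)\ell(\kappa)$. As $\xi\ne1$, there is a commutator $\kappa\in K'$ with $\ell(\kappa)\ne0$. For $\epsilon\in\{0,1\}^n$ and $j\le n$, put
\[
g_j:=\big(\lambda_1\kappa^{\epsilon_1}\lambda_1^{-1}\big)\cdots\big(\lambda_j\kappa^{\epsilon_j}\lambda_j^{-1}\big)\lambda_j.
\]
These paths have bounded steps, and $s(g_j)=O(1)$. Their $2^n$ endpoints are distinct, because $\ell(g_n\lambda_n^{-1})=\ell(\kappa)\sum_j\epsilon_j\xi(\lambda_j)$.

Fix $\delta>0$. The sequence $\pi f_y(g_j)$ has bounded increments, so we can bound it by applying \eqref{eq:sublinear} at $O(1/\delta)$ equally spaced times. For each $\epsilon$, this gives $\max_j\|\pi f_y(g_j)\|\le\delta n$ outside a set of $y$ whose measure tends to zero as $n\to\infty$, uniformly in $\epsilon$. For large $n$, Fubini's theorem gives a single $y$ for which this holds for at least half of the $\epsilon$. Thus at least $c2^n$ elements of $\Gamma$, with $c>0$ fixed, are endpoints of paths from $1$ that have $n$ bounded steps and stay at height at most $\delta n$.

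Such an endpoint has the form
\[
(a_1\kappa_1a_1^{-1})\cdots(a_n\kappa_na_n^{-1})\,a,
\]
where $a,a_j\in A$ have norm at most $\delta n$ and the $\kappa_j$ lie in a fixed finite subset of $K$. In a rational basis of $\fk$, all possible vectors $\log(a_j\kappa_ja_j^{-1})$ have entries of size at most $e^{C\delta n}$ and a common denominator at most $e^{C\delta n}$, where $C$ is independent of $\delta$ and $n$ is large. By the Baker--Campbell--Hausdorff formula, the number of possible endpoints is at most $n^Ce^{C\delta n}$, after enlarging $C$. This is a contradiction when $C\delta<\log2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
By Lemma~\ref{lem:slope}, there are bases $a_1,\dots,a_k$ of $W^*$ and $a_1',\dots,a_k'$ of $(W')^*$ with $a_i\cdot1=a_i'\cdot1$. The two actions on $\mathcal H$ commute in the graded sense, so after rescaling $\nu'$ we have $e:=\nu\cdot1=\nu'\cdot1$. By \eqref{eq:nuH},
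\[
H^*(\Lambda;\R)\,e\subset\nu\,\mathcal H=H^*(\Gamma;\R)\,e,
\]
and the reverse inclusion holds by symmetry. By Lemma~\ref{lem:compute}, the map $r\mapsto re$ is a bijection onto this common subspace from $R_\Gamma$, and also from $R_\Lambda$. So there is a degree-preserving linear bijection $\Phi\from R_\Lambda\to R_\Gamma$ with $re=\Phi(r)e$. For homogeneous $r_1,r_2\in R_\Lambda$,
\[
r_1r_2e=r_1\Phi(r_2)e=(-1)^{|r_1||r_2|}\Phi(r_2)\Phi(r_1)e=\Phi(r_1)\Phi(r_2)e.
\]
Thus $\Phi$ is an isomorphism of algebras. Since $\dim W=\dim W'$, Lemma~\ref{lem:compute} gives $H^*(\Gamma;\R)\cong H^*(\Lambda;\R)$.
\end{proof}

\end{document}
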